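\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rate}{rate}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title{The Mahowald invariant of a periodic family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Mahowald invariant asymptotically multiplies the stems of a $v_n$-periodic family by at least $(p^{n+1}-1)/(p^n-1)$, at every prime and every height. This is the rate predicted by the redshift conjecture of Mahowald and Ravenel. We show that the rate is exact at height one, and at every height for families detected by Morava $K$-theory. In particular, the constant $3$ in the Bredon--L\"offler conjecture is asymptotically best possible.
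\end{abstract}

\maketitle

\section{Introduction}

Let the group $C_2$ act on the Hopf fibration $S^3\to\mathbb{CP}^1$ by complex conjugation. The result is an element $\eta$ of the equivariant stable stem $\pi^{C_2}_\sigma$, where $\sigma$ is the sign representation. On fixed points, $\eta$ has degree $\pm2$, so none of its powers vanish.

The same map is not nilpotent in motivic homotopy theory. Guillou and Isaksen \cite{GI} conjectured the homotopy groups that result from inverting it, and Andrews and Miller \cite{AM} proved their conjecture. The article \cite{GI} points out that the Adams elements $\mu_{8j+1}$ also fail to be nilpotent motivically, and it leaves the equivariant analogues of these phenomena open.

Equivariantly, the basic problem is to locate the elements that, like $\eta$, survive passage to fixed points. Given a non-zero $2$-primary element $\alpha$ of the classical stable stem $\pi_k$, there is a largest $m$ such that $\alpha$ is the fixed point map of an element of $\pi^{C_2}_{k+m\sigma}$. The underlying maps of these elements form a coset $R(\alpha)$ in the stem $|R(\alpha)|=k+m$. This is the \emph{Mahowald invariant}, or root invariant, of $\alpha$ \cite{BG}. It is also defined at odd primes, and for elements in the homotopy of any finite spectrum \cite{MR2}. We set $|R(0)|=\infty$.

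Two conjectures have shaped the subject. The first is the Bredon--L\"offler conjecture, which says that $|R(\alpha)|\le 3|\alpha|$ in positive stems at $p=2$ \cite{Bredon,BG}. It should be compared with the inequality $|R(\alpha)|\ge2|\alpha|$ of Bredon and Jones \cite{Bredon,Jones}. The second is the redshift conjecture of Mahowald and Ravenel \cite{MR1,MR2}, which predicts that $R$ turns $v_n$-periodic families into $v_{n+1}$-periodic families.

The evidence for redshift has come from explicit calculations. The Mahowald invariants of the powers of $p$ are known \cite{Landweber,MR2}. For $p\ge5$, the invariant $R(\alpha_j)$ contains $\beta_j$ \cite{MR2,Sadofsky}. Behrens obtained some infinite families at $p=3$ \cite{Behrens1} and low-dimensional results at $p=2$ \cite{Behrens2}, and Quigley computed $\mathit{tmf}$-based approximations \cite{Quigley}.

Our first goal is a result that holds at all primes and all heights. Fix a prime $p$ and $n\ge1$. Let $X$ be a finite spectrum of type $n$, with a $v_n$-self map $v$ of degree $d>0$. A \emph{$v_n$-periodic family} in a finite spectrum $Y$ is a sequence of composites
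\[
\alpha_j\colon S^{k+jd}\longrightarrow\Sigma^{jd}X\xrightarrow{\ v^j\ }X\longrightarrow Y,
\]
in which the outer maps are fixed up to suspension. The Greek letter families in the sphere are examples. If redshift holds, then $R$ must multiply the stems of such a family by approximately $|v_{n+1}|/|v_n|$.

\begin{thm}\label{thmA}
Every $v_n$-periodic family satisfies
\[
\liminf_{j\to\infty}\frac{|R(\alpha_j)|}{|\alpha_j|}\ \ge\ \frac{p^{n+1}-1}{p^n-1}.
\]
\end{thm}

No hypothesis is needed on how the family is detected. For example, the theorem applies to families that vanish $K(n)$-locally. The bound is sharp at every height, and at height one it is always attained.

\begin{thm}\label{thmB}
Let $X$ and $v$ be as above, and let $\alpha$ belong to $\pi_*X$. Suppose that either:
\begin{enumerate}
\item the image of $\alpha$ in $K(n)_*X$ is non-zero; or
\item $n=1$, and $v^j\alpha$ is non-zero for all $j$.
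\end{enumerate}
Then
\[
\lim_{j\to\infty}\frac{|R(v^j\alpha)|}{|v^j\alpha|}=\frac{p^{n+1}-1}{p^n-1}.
\]
\end{thm}

For the sphere, we obtain an upper bound that is uniform over all elements of height one.

\begin{thm}\label{thmC}
As $\alpha$ ranges over the elements of positive stems $\pi_k$ that are non-zero in the $K(1)$-local sphere,
\[
|R(\alpha)|\le(p+1)k+o(k).
\]
For elements with non-zero complex $e$-invariant, the error term is $O(\log k)$.
\end{thm}

At $p=2$, this is an asymptotic form of the Bredon--L\"offler conjecture for these elements. It also follows that the constant in that conjecture cannot be lowered, even in large stems.

\begin{cor}\label{corD}
Let $\alpha_j$ be a $v_1$-periodic family in the sphere whose members are $K(1)$-locally non-zero. Then $|R(\alpha_j)|/|\alpha_j|$ converges to $p+1$. In particular, at $p=2$,
\[
|R(\mu_{8j+1})|=24j+o(j).
\]
\end{cor}

\begin{proof}
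Combine Theorems \ref{thmA} and \ref{thmC}. The elements $\mu_{8j+1}$ come from the Adams self map of the mod $2$ Moore spectrum, and they have non-zero complex $e$-invariant \cite{Adams}.
\end{proof}

The upper bounds in Theorem \ref{thmB} come from detection at height $n+1$. One might expect that such detection is possible for every family that is non-zero at height $n$. This turns out to be false. In the following statement, $P_{-m}$ is the stunted lens spectrum that occurs in the definition of $R$.

\begin{thm}\label{thmE}
Let $p\ge5$ and $n=p-1$. There is a finite spectrum $X$ of type $n$ and a $K(n)$-locally non-zero element $\alpha$ of $\pi_*X$ such that $v^j\alpha$ maps to zero in $\pi_*\Sigma L_{n+1}(X\wedge P_{-m})$ for all $j$ and $m$.
\end{thm}

Our results concern the stems in which Mahowald invariants lie. We do not prove that the elements of $R(\alpha_j)$ are themselves $v_{n+1}$-periodic, so the redshift conjecture in its full form is not settled here. Nor do we prove the Bredon--L\"offler conjecture for arbitrary elements.

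The main idea is to treat $|R(\alpha)|-|\alpha|$ as an order of divisibility by an Euler class. We show in Proposition \ref{prop:main} that the asymptotic order of the powers of an element can be computed in $BP$-homology. There it can be read off from the $p$-series. The passage back to homotopy has a fixed cost for each Adams--Novikov filtration, and the nilpotence theorem ensures that the number of relevant filtrations is sublinear.

Burklund \cite{Burklund} used this consequence of the nilpotence theorem to bound torsion exponents, and we borrow the idea from him. Behrens and Carlisle \cite{BC} relate redshift to periodic self maps of finite equivariant spectra. We understand that an equivariant periodicity theorem has been announced by Burklund, Hausmann, Levy, and Meier. It should give another approach to Theorem \ref{thmA}, but we do not use it.

\subsection{Organization}
Section \ref{sec:background} fixes notation and translates Mahowald invariants into orders. Section \ref{sec:rate} compares asymptotic orders in homotopy and in $BP$-homology. Section \ref{sec:selfmaps} applies this comparison to $v$ and to $v^{-1}$, which gives Theorem \ref{thmA} and a criterion for equality. Section \ref{sec:detect} verifies the criterion in the cases of Theorem \ref{thmB}. Section \ref{sec:sphere} treats the sphere, and Section \ref{sec:example} proves Theorem \ref{thmE}.

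\section{Background}\label{sec:background}

All spectra are $p$-local. Unless stated otherwise, ring spectra are only assumed to be unital and associative up to homotopy. We use the following notation.
\begin{enumerate}
\item $G$ is the cyclic group $C_p$, and $L$ is a faithful complex representation of dimension one.
\item A $G$-spectrum is a spectrum with $G$-action, in the Borel sense. An ordinary spectrum $A$ is given the trivial action, and then we also write $A^{BG}$ for $A^{hG}$.
\item $a\colon S^0\to S^L$ is the Euler class.
\item $Q_c$ is the cofiber of $a^c\colon S^{-cL}\to S^0$. It is the dual of $S(cL)_+$, so it is a commutative ring in $G$-spectra.
\item $P_m$ is the stunted lens spectrum with one cell in each dimension at least $m$. Thus $P_{2N}=(S^{NL})_{hG}$.
\item $v_i$ are the Araki generators of $BP_*$, and $I_n=(p,v_1,\dots,v_{n-1})$.
\item $\lambda_n=p^n(p-1)$, so that $|v_{n+1}|=|v_n|+2\lambda_n$.
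\item $L_n$ is localization with respect to Johnson--Wilson theory $E(n)$.
\item For a ring spectrum $B$, the fiber of the unit is $J_B$. An element of $\pi_*Y$ has \emph{$B$-filtration at least $t$} if it lifts to $J_B^{\wedge t}\wedge Y$.
\end{enumerate}

We rely on two bounds for filtrations. The first is Hopkins and Smith's reformulation of the nilpotence theorem \cite{DHS,HS}. See \cite{Mathew} and \cite{Burklund} for this version.

\begin{thm}\label{thm:curve}
There is a function $f(m)=o(m)$ with the following property. If $Y$ is any connective spectrum and $i\le m$, then every element of $\pi_iY$ of $BP$-filtration at least $f(m)$ is zero.
\end{thm}

\begin{thm}[Hopkins--Ravenel {\cite[Chapter 8]{Orange}}]\label{thm:HR}
For each $n$, there is an $h$ such that $J_{E(n)}^{\wedge h}\wedge Y\to Y$ is null for every $E(n)$-local spectrum $Y$. In particular, $Y$ is a retract of a finite extension of $E(n)$-modules.
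\end{thm}

\subsection{Orders}
For a spectrum $A$ and an integer $N$, put
\[
\Fil^NA=(S^{-NL}\wedge A)^{hG}.
\]
The Euler class gives maps $\Fil^{N+1}A\to\Fil^NA$. The colimit as $N\to-\infty$ is the Tate spectrum $A^{tG}$, and there are cofiber sequences
\begin{equation}\label{eq:norm}
\Fil^NA\longrightarrow A^{tG}\longrightarrow\Sigma A\wedge P_{-2N}.
\end{equation}

\begin{defn}
The \emph{order} $\ord_A(\theta)\in\Z\cup\{\infty\}$ of an element $\theta$ of $\pi_*A^{tG}$ is the supremum of the integers $N$ such that $\theta$ lifts to $\Fil^NA$. The order of an element of $\pi_*A$ is the order of its image under $A\to A^{hG}\to A^{tG}$.
\end{defn}

Maps of spectra do not decrease orders. We have
\[
\ord(x+y)\ge\min(\ord x,\ord y),\qquad \ord(xy)\ge\ord x+\ord y,
\]
where the product may be any pairing of spectra. When $A$ is a ring spectrum, the sequence $\ord_A(\theta^j)$ is therefore superadditive, and we can define
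\[
\rate_A(\theta)=\lim_{j\to\infty}\frac{\ord_A(\theta^j)}{j}=\sup_{j\ge1}\frac{\ord_A(\theta^j)}{j}.
\]
Note that $\rate_A(\theta^i)=i\cdot\rate_A(\theta)$ for $i\ge1$.

Let $Y$ be finite, and let $\alpha$ be a non-zero element of $\pi_kY$. By the theorems of Lin and Gunawardena \cite{Lin,AGM}, there is a least $m$ such that $\alpha$ has non-zero image in $\pi_k(\Sigma Y\wedge P_{-m})$. The Mahowald invariant is the set of lifts of this image to the bottom cell, so $|R(\alpha)|=k+m-1$. At odd primes one usually works with the summand of $P_{-m}$ that comes from $B\Sigma_p$, which gives the same value of $m$. From \eqref{eq:norm}, we obtain
\begin{equation}\label{eq:stem}
2\ord_Y(\alpha)\ \le\ |R(\alpha)|-|\alpha|\ \le\ 2\ord_Y(\alpha)+1.
\end{equation}

Finally, recall that $\pi_*BP^{BG}=BP_*[[z]]/[p](z)$, with $|z|=-2$. By the Thom isomorphism, $\pi_*\Fil^NBP$ is free of rank one over this ring. Its generator maps to $z^N$ in
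\[
\pi_*BP^{tG}=BP_*((z))/[p](z).
\]
The same statements hold for $E(n)$.

\section{Asymptotic orders}\label{sec:rate}

The goal of this section is to show that $BP$ detects rates. We begin with a form of the standard ghost lemma.

\begin{lemma}\label{lem:ghost}
Let $A$ and $C$ be rings in $G$-spectra. Let $w\colon\Sigma^dS^{ML}\to A$ be a map whose composite with $A\to A\wedge C$ is null. Let $T$ be a $G$-spectrum that has a filtration with $l$ quotients, each of the form $C\wedge U$. Then multiplication by $w^l$ is null on $A\wedge T$.
\end{lemma}

\begin{proof}
Multiplication by $w$ on $A\wedge T$ is natural in $T$, so it preserves the filtration. On $A\wedge C\wedge U$, it is multiplication by the image of $w$ in $A\wedge C$, so it is null. The result follows by induction on $l$.
\end{proof}

\begin{prop}\label{prop:main}
Let $A$ be a ring spectrum, and let $\theta$ belong to $\pi_dA^{tG}$. Suppose that either:
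\begin{enumerate}
\item $A$ is bounded below, and $B=BP$; or
\item $A$ is $E(n)$-local, and $B=E(n)$.
\end{enumerate}
Then $\rate_A(\theta)=\rate_{B\wedge A}(\theta)$.
\end{prop}

\begin{proof}
The inequality $\le$ is clear. For the other inequality, it suffices to show that $\rate_A(\theta)\ge N$ whenever $\ord_{B\wedge A}(\theta)\ge N$, since we may apply this to each power of $\theta$.

The element $\theta$ lifts to some stage of the filtration for $A$, and its image lifts to $\Fil^N(B\wedge A)$. These two lifts agree in $\pi_d(B\wedge A)^{tG}$, so they agree at a finite stage. Thus there is an integer $c\ge1$ and a lift
\[
w\in\pi_d\Fil^{M}A,\qquad M=N-c,
\]
of $\theta$ whose image in $\Fil^M(B\wedge A)$ lifts to $\Fil^N(B\wedge A)$. In other words, the map $w\colon\Sigma^dS^{ML}\to A$ becomes null in $A\wedge Q_c\wedge B$. The integer $c$ is now fixed.

Let $i,t\ge1$, and put $l=i+t-1$. The $G$-spectrum $Q_{ci}$ has a filtration with quotients $S^{-crL}\wedge Q_c$ for $0\le r<i$. The cofiber $T_t$ of $J_B^{\wedge t}\to S^0$ has a filtration with quotients $B\wedge J_B^{\wedge s}$ for $0\le s<t$. Filter $Q_{ci}\wedge T_t$ by the value of $r+s$. This filtration has only $l$ quotients, and each has the form $Q_c\wedge B\wedge U$. By Lemma \ref{lem:ghost}, $w^l$ is null in $A\wedge Q_{ci}\wedge T_t$.

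Consider the cofiber sequence
\[
\Fil^{lM+ci}A\longrightarrow\Fil^{lM}A\longrightarrow Y=(S^{-lML}\wedge Q_{ci}\wedge A)^{hG}.
\]
The spectrum $Y$ is the smash product of $A$ with the dual of the Thom spectrum of $lML$ over the finite lens space $S(ciL)/G$. The same description holds with $A\wedge T_t$ in place of $A$. The previous paragraph therefore says that the image $\bar w$ of $w^l$ in $\pi_{ld}Y$ has $B$-filtration at least $t$. If $\bar w$ is zero, then
\begin{equation}\label{eq:loss}
\ord_A(\theta^l)\ \ge\ lM+ci\ =\ lN-c(t-1).
\end{equation}
It remains to show that $\bar w$ vanishes for some $t=o(l)$.

In case (2), the spectrum $Y$ is $E(n)$-local, and we can take $t=h$ by Theorem \ref{thm:HR}. In case (1), the cells of the dual Thom spectrum have dimension at least $-(2lM+2ci-1)$, which exceeds $-2lN$. If $A$ is $(-b)$-connective, then $\bar w$ lies at most $l(d+2N)+b$ stems above the connectivity of $Y$. This quantity is $O(l)$, so Theorem \ref{thm:curve} allows $t=o(l)$.
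\end{proof}

\begin{rmk}
The proof is quantitative. In case (1), the loss in \eqref{eq:loss} is at most a constant times $f(Cl)$, for a constant $C$.
\end{rmk}

\section{The order of a periodic self map}\label{sec:selfmaps}

Fix a finite spectrum $X$ of type $n\ge1$, with a $v_n$-self map $v$ of degree $d=e|v_n|$. Let $A=\End(X)=DX\wedge X$, and regard $v$ as an element of $\pi_dA$. The following lemma is due to Hopkins and Smith \cite{HS}.

\begin{lemma}\label{lem:scalar}
In $\pi_*(BP\wedge A)$, the elements $p,v_1,\dots,v_{n-1}$ are nilpotent, and $v^i=v_n^{ie}$ for some $i\ge1$.
\end{lemma}

\begin{proof}
After replacing $v$ by a power, we may assume that $v=v_n^e$ in $K(n)_*A$. We have $K(m)_*A=0$ for $m<n$, and $v$ is nilpotent in $K(m)_*A$ for $n<m\le\infty$. The image of $v_r\in BP_*$ in $K(m)_*BP$ is zero for $r<m$ and is $v_m$ for $r=m$. Hence $v-v_n^e$ and the $v_r$ with $r<n$ are nilpotent in every $K(m)_*(BP\wedge A)$. By the nilpotence theorem \cite[Theorem 3]{HS}, they are nilpotent in $\pi_*(BP\wedge A)$. Since $v_n$ is central and $p$ is nilpotent, $v^i=v_n^{ie}$ when $i$ is a large power of $p$.
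\end{proof}

\begin{lemma}\label{lem:pseries}
\mbox{}
\begin{enumerate}
\item $\rate_{BP\wedge A}(v_n)\ge\lambda_n$.
\item The element $v_n$ is invertible in $\pi_*(E(n+1)\wedge A)^{tG}$, and $\rate(v_n^{-1})\ge-\lambda_n$ there.
\end{enumerate}
\end{lemma}

\begin{proof}
The $p$-series is the formal sum of the terms $v_rz^{p^r}$. Therefore,
\[
[p](z)\equiv v_nz^{p^n}+v_{n+1}z^{p^{n+1}}\pmod{I_n,\ z^{p^{n+1}+1}}.
\]
In $\pi_*BP^{tG}$, we can solve for $v_n$ to obtain
\[
v_n=z^{\lambda_n}\zeta+\iota,
\]
where $\zeta\in BP_*[[z]]$ has constant term $-v_{n+1}$, and $\iota$ belongs to the ideal generated by $I_n$. By Lemma \ref{lem:scalar}, we have $\iota^T=0$ in $\pi_*(BP\wedge A)^{tG}$ for some $T$. Hence
\[
v_n^j=\sum_{s<T}\binom js\,\iota^s\,(z^{\lambda_n}\zeta)^{j-s}.
\]
This has order at least $\lambda_nj-C$, with $C$ independent of $j$, which proves (1).

In $E(n+1)_*[[z]]$, the series $\zeta$ is a unit. So $v_n$ is a unit plus a nilpotent element. The same expansion and the same estimate are then valid for negative $j$, which proves (2).
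\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Lemmas \ref{lem:scalar} and \ref{lem:pseries} give $\rate_{BP\wedge A}(v)\ge e\lambda_n$. By Proposition \ref{prop:main}, $\rate_A(v)\ge e\lambda_n$ as well.

Composition with the two fixed maps in the definition of the family gives a map of spectra $\Sigma^kA\to Y$ that takes $v^j$ to $\alpha_j$. Thus $\ord_Y(\alpha_j)\ge e\lambda_nj-o(j)$. Now \eqref{eq:stem} gives
\[
|R(\alpha_j)|\ \ge\ je\,(|v_n|+2\lambda_n)-o(j)\ =\ je\,|v_{n+1}|-o(j),
\]
while $|\alpha_j|=je\,|v_n|+k$.
\end{proof}

Applying the same method to $v^{-1}$ produces upper bounds.

\begin{prop}\label{prop:upper}
The map $v$ acts invertibly on $(L_{n+1}X)^{tG}$. If an element $\theta$ of $\pi_*(L_{n+1}X)^{tG}$ has finite order, then
\[
\ord_{L_{n+1}X}(v^j\theta)\le e\lambda_nj+o(j).
\]
\end{prop}

\begin{proof}
By Lemmas \ref{lem:scalar} and \ref{lem:pseries}, $v$ is invertible in $\pi_*(E(n+1)\wedge A)^{tG}$. So it acts invertibly on $(M\wedge X)^{tG}$ for every $E(n+1)$-module $M$. By Theorem \ref{thm:HR}, it acts invertibly on $(L_{n+1}X)^{tG}$, and therefore also on $(L_{n+1}A)^{tG}$.

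We thus have an element $v^{-1}$ of the ring $\pi_*(L_{n+1}A)^{tG}$. Lemma \ref{lem:pseries}(2) and Proposition \ref{prop:main}(2) show that its rate is at least $-e\lambda_n$. The result follows from the inequality
\[
\ord(\theta)\ \ge\ \ord(v^{-j})+\ord(v^j\theta).\qedhere
\]
\end{proof}

\section{Detection at the next height}\label{sec:detect}

In order to use Proposition \ref{prop:upper}, we need to show that certain elements have finite order. We do this by mapping to fixed points of Morava $E$-theory.

Let $E$ be Morava $E$-theory of height $n+1$ over $\F_{p^{n+1}}$. The center $\Z_p^\times$ of the stabilizer group acts on $E$ by $E_\infty$-ring maps \cite{GH}. It acts trivially on $\pi_0E$, and we normalize the action so that $\gamma$ acts on $\pi_2E$ as multiplication by $\gamma$. Let $\Gamma$ be either the trivial group or the discrete group
\begin{equation}\label{eq:Gamma}
\langle1+p\rangle\cong\Z\quad(p\text{ odd}),\qquad\langle-1,3\rangle\cong C_2\times\Z\quad(p=2).
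\end{equation}
Put $F=E^{hΓ}$. In this section $z$ denotes a coordinate of degree zero. Every element of $\Gamma$ is congruent to $1$ modulo $p$, so $\Gamma$ acts trivially on $E^0(BG)=E_0[[z]]/[p](z)$.

It follows from the Hopkins--Ravenel theorem that finite groups act nilpotently on $E$ (see \cite{Mathew}). Since $\Z$ has cohomological dimension one, this has two consequences. First, $F$ is a retract, as an $F$-module, of a finite extension of $E$-modules. Second, the homotopy fixed point spectral sequences below have horizontal vanishing lines at a finite page.

\begin{lemma}\label{lem:separated}
Every non-zero element of $\pi_*(F\wedge X)^{tG}$ has finite order.
\end{lemma}

\begin{proof}
Consider the homotopy fixed point spectral sequence for the action of $\Gamma$ on $E^{BG}$. Differentials on $E^0(BG)$ take values in subquotients of groups $H^r(\Gamma;-)$ with $r\ge3$. These groups are killed by $p$, and only finitely many $r$ can occur. By the Leibniz rule, there is a $b$ such that $p^bx$ and $x^{p^b}$ are permanent cycles for all $x$ in $E^0(BG)$. It follows that $E^0(BG)$ is a finite module over its subring $\cO$ of permanent cycles. By the Eakin--Nagata theorem, $\cO$ is Noetherian.

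Choose an element $t$ of $\pi_0F^{BG}$ that lifts $z^{p^b}$. Fix $k$, and put $M=\pi_k(F\wedge X)^{BG}$. The spectral sequence for $(E\wedge X)^{BG}$ gives a finite filtration of $M$ whose quotients are finitely generated $\cO$-modules. In particular, the $t$-power torsion submodule $M'$ of $M$ is killed by a single power of $t$.

Regard $t$ as a self map of the $G$-spectrum $F$. After extending scalars to $E$, it is a unit times a power of $a$. Since $F$ is a retract of a finite extension of $E$-modules, we conclude:
\begin{enumerate}
\item some power $a^c$ is null on the cofiber $F/t$;
\item $t$ is nilpotent on each $F\wedge Q_N$.
\end{enumerate}
By (2), the spectrum $(F\wedge X)^{BG}=\lim_N(F\wedge X\wedge Q_N)^{hG}$ is $t$-complete. So $M$ is derived $t$-complete, and so is $M/M'$. Being also $t$-torsion free, $M/M'$ is $t$-adically separated.

By (1), $t$ acts invertibly on $(F\wedge X)^{tG}$, so $M'$ maps to zero in $\pi_k(F\wedge X)^{tG}$. By (2), the kernel of this map is no larger than $M'$. Finally, (1) implies that $a^{cj}$ is null on $F/t^j$, so the image of $\pi_k\Fil^{cj}(F\wedge X)$ in $M$ lies in $t^jM$. An element of infinite order therefore belongs to the intersection of the groups $t^j(M/M')$, which is zero.
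\end{proof}

\begin{prop}\label{prop:split}
Let $n=1$, and let $\Gamma$ be as in \eqref{eq:Gamma}. If an element of $\pi_*X$ is non-zero in $\pi_*L_{K(1)}X$, then it is non-zero in $\pi_*(F\wedge X)^{tG}$.
\end{prop}

\begin{proof}
Let $B=E^{tG}$. It is even periodic, its homotopy is torsion free, and $\pi_0B/p$ is the field $\F_{p^2}((z))$. Over this field, the formal group has height exactly one.

Let $K$ be $p$-complete complex $K$-theory, on which $\Gamma$ acts by Adams operations. Let $B'$ be the $p$-completion of $B\wedge K$, with the diagonal action. The ring $\pi_0(B\wedge K)$ is torsion free. Rationally, it is generated by $\pi_0B$, by $\pi_0K$, and by the ratio of the two periodicity classes and its inverse. Hence $\Gamma$ acts trivially on it, and so also on its completion $V=\pi_0B'$.

The ring $V/p$ classifies isomorphisms between two formal groups of height one over $\pi_0B/p$. It is therefore non-zero and ind-\'etale over this field. In particular, $V$ is the completion of a free $\Z_p$-module with a basis containing $1$.

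We claim that $K^{h\Gamma}\to(B')^{h\Gamma}$ has a retraction. Suppose first that $p$ is odd, and let $\psi$ be the generator of $\Gamma$. The $K$-module $B'$ is the completion of a free module, so there is a $K$-linear map $r\colon B'\to K$ with $r(1)=1$. The maps $r\psi$ and $\psi r$ are both $\psi$-semilinear, and they agree on a basis. So they are homotopic, and $r$ induces a map on the fibers of $\psi-1$. Its composite with $K^{h\Gamma}\to(B')^{h\Gamma}$ is an equivalence, which proves the claim.

Now suppose that $p=2$. In the homotopy fixed point spectral sequence for $(B')^{hC_2}$, the differential $d_3$ on $V$ amounts to a derivation of $V/2$. By the theorem of Hahn and Shi \cite{HaSh}, $E$ is Real oriented and has a unit in degree $1+\sigma$. We may therefore take $z$ to be this unit times the Real Euler class of the complexified sign representation of $G$. Then $z$ is a permanent cycle. A derivation that kills $z$ vanishes on $\F_4((z))$, since this field is spanned by $1$ and $z$ over its squares. It then vanishes on the ind-\'etale algebra $V/2$.

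Consequently, the spectral sequence is the completed tensor product of $V$ with the spectral sequence for $KO=K^{hC_2}$. So $(B')^{hC_2}$ is the completion of a free $KO$-module, with $\pi_0$ equal to $V$. The argument for odd $p$ now applies, with $KO$ in place of $K$ and with $\psi=\psi^3$.

The $K(1)$-local sphere is a retract of $K^{h\Gamma}$ \cite{Bousfield}. By the claim, the given element is non-zero in $\pi_*((B')^{h\Gamma}\wedge X)$. But the unit of $(B')^{h\Gamma}$ factors through $F^{tG}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
We first show that $\alpha$ is non-zero in $\pi_*(F\wedge X)^{tG}$ for a suitable $\Gamma$.

In case (1), take $\Gamma$ to be trivial. The ring spectrum $E^{tG}$ is not $K(n)$-acyclic \cite{HoSa}. So $K(n)_*X\to K(n)_*(E^{tG}\wedge X)$ is injective, by the K\"unneth theorem.

In case (2), the telescope conjecture at height one identifies $v^{-1}X$ with $L_{K(1)}X$ (see \cite{Bousfield}). So Proposition \ref{prop:split} applies.

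By Lemma \ref{lem:separated}, $\alpha$ has finite order in $F\wedge X$. The map $X\to F\wedge X$ factors through $L_{n+1}X$, so $\alpha$ has finite order in $L_{n+1}X$. Proposition \ref{prop:upper} now gives
\[
\ord_X(v^j\alpha)\le\ord_{L_{n+1}X}(v^j\alpha)\le e\lambda_nj+o(j).
\]
Combine this with \eqref{eq:stem} and Theorem \ref{thmA}.
\end{proof}

\section{The sphere at height one}\label{sec:sphere}

An element of the image of $J$ can be divisible by a large power of $p$, so there is no single Moore spectrum that detects all of them. We handle these elements with a direct calculation.

Put $\gamma=1+p$. Let $\psi$ be the multiplicative Adams operation on $BP$ that acts on $\pi_{2r}$ by $\gamma^r$ \cite{Novikov}.

\begin{prop}\label{prop:e}
Let $r>0$, and let $\alpha$ be an element of $\pi_{2r-1}$ with non-zero complex $e$-invariant. Let $p^b$ be the largest power of $p$ that divides $\gamma^r-1$. Then
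\[
|R(\alpha)|\le2(p+1)r+2(p-1)(b-1).
\]
\end{prop}

\begin{proof}
The element $\alpha$ is detected on the $1$-line of the Adams--Novikov spectral sequence. By the known structure of this line \cite[Theorem 5.2.6]{Green}, $r=m(p-1)$ for some $m$, and $\alpha$ is detected by the boundary of $x/p^i$. Here $1\le i\le b$, and $x\in BP_{2r}$ is congruent to a unit multiple of $v_1^m$ modulo $p$.

Let $J$ be the fiber of $\psi-1\colon BP\to BP$. The unit lifts to $J$. The image of $\alpha$ in $\pi_{2r-1}J=BP_{2r}/p^b$ is $(\gamma^r-1)x/p^i$, which is a unit multiple of $p^{b-i}x$.

In $\pi_*BP^{tG}$, we have $\psi(z)=\gamma^{-1}[\gamma](z)=\gamma^{-1}z$. So $\psi$ acts on $\pi_{2r}BP^{tG}$ by $\gamma^r$, and
\[
\pi_{2r-1}J^{tG}=(\pi_{2r}BP^{tG})/p^b.
\]
Suppose that $\alpha$ has order at least $N$. Since $\Fil^NBP$ has even homotopy, $\pi_{2r-1}\Fil^NJ$ is a quotient of $\pi_{2r}\Fil^NBP$. We obtain an equation
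\begin{equation}\label{eq:e}
p^{b-i}x=z^Ng+p^bh
\end{equation}
in $\pi_{2r}BP^{tG}$, where $g$ is a power series and $h$ is a Laurent series in $z$.

Set $v_2=1$ and $v_s=0$ for $s\ge3$, and map \eqref{eq:e} to $\Lambda[z^{-1}]$, where
\[
\Lambda=\Z_p[[v_1,z]]/(z^{-1}[p](z)).
\]
This is a regular local ring with parameters $v_1$ and $z$. In $\Lambda$, the formal sum of $pz$, $v_1z^p$, and $z^{p^2}$ vanishes. It follows that $p$ is a unit multiple of $z^{p-1}\pi$, where
\[
\pi=v_1+uz^{\lambda_1}
\]
for a unit $u$. The quotient $\Lambda/\pi$ is a discrete valuation ring with uniformizer $z$, and $v_1$ has valuation $\lambda_1$ in it.

Equation \eqref{eq:e} shows that $\pi^{b-i}$ divides $g$ in $\Lambda$. Divide the equation by $\pi^{b-i}$, and reduce modulo $\pi$. Since $i\ge1$, the last term disappears, and we find that $z^N$ divides $z^{(p-1)(b-i)}v_1^m$ in $\Lambda/\pi$. Therefore,
\[
N\le m\lambda_1+(p-1)(b-i)\le pr+(p-1)(b-1).
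\]
Now apply \eqref{eq:stem}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
If $\alpha$ has non-zero complex $e$-invariant, then Proposition \ref{prop:e} applies, and $b=O(\log k)$. By the known homotopy of the $K(1)$-local sphere \cite{Adams,Bousfield}, this covers all cases when $p$ is odd. It also covers $k\equiv7\pmod 8$ when $p=2$.

In the remaining cases, $p=2$ and $\pi_kL_{K(1)}S^0$ is killed by $8$. Let $X$ be the mod $8$ Moore spectrum, with a $v_1$-self map $v$ of degree $d$. Then $\alpha$ has non-zero image in the homotopy of $L_{K(1)}X=v^{-1}X$. This image has the form $v^j\theta$, where $0\le j\le k/d$ and $\theta$ is one of the finitely many non-zero elements in degrees between $0$ and $d-1$.

Since $v$ acts invertibly on $(L_2X)^{tG}$, the map $X\to(L_2X)^{tG}$ extends over $v^{-1}X$. Each $\theta$ has the form $v^{-s}\beta$ with $\beta$ in $\pi_*X$. By Proposition \ref{prop:split}, it has non-zero image in $\pi_*(F\wedge X)^{tG}$. By Lemma \ref{lem:separated}, its image in $\pi_*(L_2X)^{tG}$ has finite order.

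Apply Proposition \ref{prop:upper} to these finitely many elements. Here $e\lambda_1=d$, so the order of $\alpha$ is at most $k+o(k)$. The result follows from \eqref{eq:stem}.
\end{proof}

\section{A family that is not detected at the next height}\label{sec:example}

The element $\beta_1$ plays the role at odd primes that $\eta$ plays at $p=2$. Its powers are non-zero on the Adams--Novikov $E_2$-page, and they reach high filtration before they are killed. We compare this filtration with the cohomological dimension of a stabilizer group. To our recollection, the same comparison underlies recently announced counterexamples to weak chromatic splitting, and we claim no originality for it.

\begin{proof}[Proof of Theorem \ref{thmE}]
Put $\beta=\beta_1^{(p-1)^2}$, and let $EO$ be the homotopy fixed points of $C_p$ acting on Morava $E$-theory of height $n=p-1$. By the calculation of Hopkins and Miller, $\beta$ is non-zero in $\pi_*EO$ (see \cite[Section 2]{Nave}).

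The spectrum $EO$ is the limit of a tower $EO\wedge X_i$, where the $X_i$ are generalized Moore spectra of type $n$ \cite{HoSt}. The homotopy groups of each $EO\wedge X_i$ are finite. Hence $\beta$ is non-zero in $\pi_*(EO\wedge X)$ for some $X=X_i$. Let $\alpha$ be the image of $\beta$ on the bottom cell of $X$. It is $K(n)$-locally non-zero.

Now consider height $n+1=p$. Since $p-1$ does not divide $p$, the stabilizer group has no $p$-torsion, and its cohomological dimension is $p^2$. So the Adams--Novikov spectral sequence for the $K(p)$-local sphere vanishes above filtration $p^2$ (see \cite{HoSt}). The filtration of $\beta$ is at least $2(p-1)^2$, which exceeds $p^2$ when $p\ge5$. Therefore $\beta$ is zero in the $K(p)$-local sphere, and $\alpha$ is zero in $\pi_*L_{K(n+1)}X$.

By the chromatic fracture square, the fiber of $L_{n+1}X\to L_{K(n+1)}X$ has the form $W\wedge X$, where $W$ is $E(n)$-local. The spectrum $W^{tG}$ is a module over $(L_nS^0)^{tG}$, which has the Bousfield class of $L_{n-1}S^0$ \cite{HoSa}. Since $X$ has type $n$, we get $(W\wedge X)^{tG}=0$. Thus
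\[
(L_{n+1}X)^{tG}\simeq(L_{K(n+1)}X)^{tG},
\]
and every $v^j\alpha$ is zero in this spectrum. The map to $\Sigma L_{n+1}(X\wedge P_{-m})$ factors through it, by \eqref{eq:norm}.
\end{proof}

\begin{rmk}
The elements $v^j\alpha$ in Theorem \ref{thmE} are all non-zero, so they have Mahowald invariants, and Theorem \ref{thmA} applies to them. We do not know whether the inequality is strict for this family.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{Adams} J. F. Adams, \emph{On the groups $J(X)$. IV}, Topology \textbf{5} (1966).

\bibitem{AGM} J. F. Adams, J. H. Gunawardena, and H. Miller, \emph{The Segal conjecture for elementary abelian $p$-groups}, Topology \textbf{24} (1985).

\bibitem{AM} M. Andrews and H. Miller, \emph{Inverting the Hopf map}, J. Topol. \textbf{10} (2017).

\bibitem{Behrens1} M. Behrens, \emph{Root invariants in the Adams and Adams--Novikov spectral sequences}, Trans. Amer. Math. Soc. \textbf{358} (2006).

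\bibitem{Behrens2} M. Behrens, \emph{Some root invariants at the prime 2}, Geom. Topol. Monogr. \textbf{10} (2007).

\bibitem{BC} M. Behrens and J. Carlisle, \emph{Periodic phenomena in equivariant stable homotopy theory}, preprint (2024).

\bibitem{Bousfield} A. K. Bousfield, \emph{The localization of spectra with respect to homology}, Topology \textbf{18} (1979).

\bibitem{Bredon} G. E. Bredon, \emph{Equivariant stable stems}, Bull. Amer. Math. Soc. \textbf{73} (1967).

\bibitem{BG} R. Bruner and J. Greenlees, \emph{The Bredon--L\"offler conjecture}, Experiment. Math. \textbf{4} (1995).

\bibitem{Burklund} R. Burklund, \emph{How big are the stable homotopy groups of spheres?}, preprint (2022).

\bibitem{DHS} E. S. Devinatz, M. J. Hopkins, and J. H. Smith, \emph{Nilpotence and stable homotopy theory. I}, Ann. of Math. \textbf{128} (1988).

\bibitem{GH} P. G. Goerss and M. J. Hopkins, \emph{Moduli spaces of commutative ring spectra}, in Structured Ring Spectra, Cambridge Univ. Press, 2004.

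\bibitem{GI} B. J. Guillou and D. C. Isaksen, \emph{The $\eta$-local motivic sphere}, J. Pure Appl. Algebra \textbf{219} (2015).

\bibitem{HaSh} J. Hahn and X. D. Shi, \emph{Real orientations of Lubin--Tate spectra}, Invent. Math. \textbf{221} (2020).

\bibitem{HS} M. J. Hopkins and J. H. Smith, \emph{Nilpotence and stable homotopy theory. II}, Ann. of Math. \textbf{148} (1998).

\bibitem{HoSa} M. Hovey and H. Sadofsky, \emph{Tate cohomology lowers chromatic Bousfield classes}, Proc. Amer. Math. Soc. \textbf{124} (1996).

\bibitem{HoSt} M. Hovey and N. P. Strickland, \emph{Morava $K$-theories and localisation}, Mem. Amer. Math. Soc. \textbf{139} (1999).

\bibitem{Jones} J. D. S. Jones, \emph{Root invariants, cup-$r$-products and the Kahn--Priddy theorem}, Bull. London Math. Soc. \textbf{17} (1985).

\bibitem{Landweber} P. S. Landweber, \emph{On equivariant maps between spheres with involutions}, Ann. of Math. \textbf{89} (1969).

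\bibitem{Lin} W. H. Lin, \emph{On conjectures of Mahowald, Segal and Sullivan}, Math. Proc. Cambridge Philos. Soc. \textbf{87} (1980).

\bibitem{MR1} M. E. Mahowald and D. C. Ravenel, \emph{Toward a global understanding of the homotopy groups of spheres}, Contemp. Math. \textbf{58}, Part II (1987).

\bibitem{MR2} M. E. Mahowald and D. C. Ravenel, \emph{The root invariant in homotopy theory}, Topology \textbf{32} (1993).

\bibitem{Mathew} A. Mathew, \emph{Examples of descent up to nilpotence}, in Geometric and Topological Aspects of the Representation Theory of Finite Groups, Springer, 2018.

\bibitem{Nave} L. S. Nave, \emph{The Smith--Toda complex $V((p+1)/2)$ does not exist}, Ann. of Math. \textbf{171} (2010).

\bibitem{Novikov} S. P. Novikov, \emph{The methods of algebraic topology from the viewpoint of cobordism theory}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{31} (1967).

\bibitem{Quigley} J. D. Quigley, \emph{tmf-based Mahowald invariants}, Algebr. Geom. Topol. \textbf{22} (2022).

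\bibitem{Green} D. C. Ravenel, \emph{Complex Cobordism and Stable Homotopy Groups of Spheres}, Academic Press, 1986.

\bibitem{Orange} D. C. Ravenel, \emph{Nilpotence and Periodicity in Stable Homotopy Theory}, Ann. of Math. Stud. \textbf{128}, Princeton Univ. Press, 1992.

\bibitem{Sadofsky} H. Sadofsky, \emph{The root invariant and $v_1$-periodic families}, Topology \textbf{31} (1992).

\end{thebibliography}

\end{document}
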